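\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\PN}{\mathbb{P}^N}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\reg}{\mathrm{reg}}

\begin{document}

\title{Jet Differentials on Subvarieties of Small Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\PN$ be any smooth complex subvariety of dimension $n$
and codimension $c\leq n$ which lies on no hypersurface of degree less
than a constant depending only on $N$.  We show that $X$ carries jet
differentials of order $k$ vanishing on an ample divisor if and only
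if $kc\geq n$.  This was known for complete intersections.  If $c=n$,
then the cotangent bundle of $X$ is big, and its volume is asymptotic
to the square of the degree of $X$.

There is also a version for subvarieties of the smooth locus of an
arbitrary projective variety.
\end{abstract}

\maketitle

There are many smooth subvarieties $X\subset\PN$ whose codimension $c$
is at most their dimension $n$ and which are not complete
intersections.  In codimension $3$ one has the Pfaffian subvarieties,
which by Walter's theorem \cite{W} include all the smooth ones in
$\PP^8$ and $\PP^9$.  One also has determinantal varieties, and the
preimage of any given example under a general endomorphism of $\PN$.
No structure theorem covers them all.  Nevertheless they are expected
to resemble complete intersections.  Hartshorne's Conjecture \cite{Ha}
says that they are complete intersections when $n>2c$.  Throughout the
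range $c\leq n$, those which are not of general type are conjectured
to have bounded degree (see \cite{AT}).

A complete intersection of large multidegree has a property much finer
than being of general type, and one which detects its codimension.  By
theorems of Diverio \cite{D1,D2} and Brotbek \cite{B}, its first jet
differentials appear in order exactly $\lceil n/c\rceil$.  We will
show that the complete intersection hypothesis can be dropped when
$c\leq n$.

We work over $\CC$.  Let $X\subset\PN$ be smooth and irreducible of
degree $d$, with hyperplane class $H$ and normal bundle $\NN$.  Its
\emph{initial degree} $s$ is the least degree of a hypersurface
containing it.  For $1\leq k\leq n$ we consider two bundles over $X$.
The first is the Grassmann bundle $G_k$ of rank $k$ quotients of
$\Omega_X$, on which $q_k$ denotes the first Chern class of the
universal quotient.  The second is the Demailly--Semple bundle $X_k$
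of $k$-jets, with tautological class $u_k$.  The sections of $mu_k$
are the invariant jet differentials of order $k$ and weight $m$
\cite{De}.  Note that $q_1=u_1$ is the tautological class on
$\PP(\Omega_X)$, and that $q_n=K_X$.

\begin{theorem}
\label{main}
For every $N$ there are constants $s_0$ and $\varepsilon>0$ with the
following property.  Let $X\subset\PN$ be a smooth subvariety of
dimension $n$, codimension $1\leq c\leq n$ and initial degree $s\geq
s_0$.  Let $1\leq k\leq n$.

\textup{(a)} If $kc\geq n$, then $q_k-\varepsilon sH$ is big on $G_k$,
and $u_k-\varepsilon sH$ is big on $X_k$.

\textup{(b)} If $kc<n$, then no positive multiple of $q_k$ or of $u_k$
has a nonzero section.
\end{theorem}

Nothing is assumed about the equations or the cohomology of $X$, and
$X$ need not be general in its Hilbert scheme.  Part (a) implies that
all entire curves in $X$ satisfy a common nontrivial algebraic
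differential equation of order $\lceil n/c\rceil$ (see \cite{De}).  In
codimension $3$ the theorem gives:

\begin{corollary}
Let $X$ be a smooth subvariety of codimension $3$ and of sufficiently
large initial degree.  If $X\subset\PP^6$, then its cotangent bundle
is big.  If $X$ lies in $\PP^7$, $\PP^8$ or $\PP^9$, then it has no
symmetric differentials, but it has $2$-jet differentials vanishing on
an ample divisor.
\end{corollary}

For $c=n$ we can count the symmetric differentials.  Put
\[
\vol(\Omega_X)=\limsup_{m\to\infty}
\frac{h^0(X,S^m\Omega_X)}{m^{2n-1}/(2n-1)!}.
\]

\begin{theorem}
\label{volume}
For every $n$ there are constants $s_0$ and $B$ such that the
following holds for all $s\geq s_0$.  Let $X,X'\subset\PP^{2n}$ be
smooth $n$-folds of degrees $d,d'$ and of initial degrees at least
$s$.  Then
\[
|\vol(\Omega_X)-d^2|\leq Bd^2/s,
\]
and every dominant rational map $X\dashrightarrow X'$ has degree at
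most $(1+B/s)(d/d')^2$.
\end{theorem}

Thus the degree of such an $X$ is a birational invariant up to a
factor $1+O(1/s)$.  The bound on maps is asymptotically sharp.  For if
$X$ is the preimage of $X'$ under a general endomorphism given by
forms of degree $m$, then $d=m^nd'$, the initial degree is multiplied
by $m$, and the map $X\to X'$ has degree $m^{2n}=(d/d')^2$.

Both hypotheses of Theorem \ref{main}(a) are needed.  Every smooth
projective $n$-fold embeds in $\PP^{2n+1}$ with arbitrarily large
initial degree, by general sections of a high power of an ample line
bundle.  Large initial degree cannot be replaced by large degree, as a
hypersurface in a linear subspace shows.

Part (a) is the substance of the theorem.  Part (b) holds for every
$s$ and is essentially known \cite{S1,PR}; we include a short proof.
For complete intersections, the existence of jet differentials is the
theorem of Diverio and Brotbek quoted above.  For \emph{general}
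complete intersections one even has ampleness statements
\cite{BD,X,E}, which we do not claim here.  For surfaces in $\PP^4$
the bigness of $\Omega_X$ can be read off from the double point
formula, Halphen's bound and Bogomolov's criterion $c_1^2>c_2$.

The main theorem has a relative form, in which $\PN$ is replaced by
any variety which is smooth along $X$.

\begin{theorem}
\label{relative}
For every $N$ and $\delta$ there are constants $s_0$ and
$\varepsilon>0$ with the following property.  Let $Y\subset\PN$ be an
irreducible variety of degree $\delta$.  Let $X\subset Y_{\reg}$ be a
smooth projective subvariety of dimension $n\geq N/2$ and of
codimension $r\geq1$ in $Y$.  Suppose that every hypersurface of
degree less than $s$ containing $X$ contains $Y$, where $s\geq s_0$.
Then $q_k-\varepsilon sH$ and $u_k-\varepsilon sH$ are big for
$n/r\leq k\leq n$.
\end{theorem}

These results fall short of the boundedness conjecture mentioned at
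the outset.  That conjecture was proved by Ellingsrud and Peskine for
surfaces in $\PP^4$ \cite{EP}, by Braun, Ottaviani, Schneider and
Schreyer for threefolds in $\PP^5$ \cite{BOSS}, and by Schneider for
$n\geq c+2$ \cite{S2}.  The case $k=n$ of Theorem \ref{relative} shows
only the following.  Given a sequence of counterexamples $X_i$ of
unbounded degree, choose a subsequence and varieties $Y_i\supset X_i$
of bounded degree whose dimension is as small as possible.  Then all
but finitely many $X_i$ meet the singular locus of $Y_i$.  We have not
been able to exclude this.

\subsection{Outline of the Paper}

The first section goes through the Morse inequality argument of
Diverio and Brotbek for an arbitrary smooth $X$.  It turns out to need
a single inequality among the Chern numbers of $\NN$ (Proposition
\ref{condition}).  For a complete intersection these numbers are
explicit polynomials in the multidegree.  In general we know only one
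Chern class, namely $c_c(\NN)=dH^c$.

In the second section we use the inverse B\'ezout theorem of Chardin,
Philippon and Walsh to embed $\NN$ in a sum of line bundles whose top
Chern class exceeds that of $\NN$ by at most a bounded factor
(Proposition \ref{equations}).

The third section deduces the inequality.  The degrees of the line
bundles may have quite different orders of magnitude, so the Chern
numbers which we can bound from below may be far smaller than those we
have to beat.  We get around this by assigning weights which make one
known Chern number dominant.  This produces a big divisor on a fiber
power of an incidence variety, and bigness survives when the weights
are removed (Proposition \ref{growth}).  Theorem \ref{main}(a)
follows.

The fourth section proves Theorems \ref{main}(b) and \ref{volume}, and
the fifth proves Theorem \ref{relative}.

\section{The Diverio--Brotbek Proof}

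In this section $X\subset\PN$ is any smooth subvariety of dimension
$n$.  A number or a polynomial is called \emph{universal} if it
depends only on $N$, $n$ and the indices in play.  We omit pullbacks
from the notation.

We write $\PP(\EE)$ for the bundle of rank one quotients of $\EE$.  We
write $h_j(\EE)$ for the Segre classes, normalized by
$h(\EE)=c(\EE^\vee)^{-1}$, and
$h_\lambda(\EE)=\det(h_{\lambda_i-i+j}(\EE))$ for the Schur classes.
Since $h(\Omega_X)=c(\NN)(1+H)^{-N-1}$, both $h_j(\Omega_X)$ and
$h_j(\Omega_X(2))$ have the form
\begin{equation}
\label{segre}
c_j(\NN)+\sum_{i<j}(\text{universal constant})\,c_i(\NN)H^{j-i}.
\end{equation}

We will use Siu's inequality (\cite{L} Theorem 2.2.15 and Example
2.2.33).  If $F$ and $G$ are nef real divisor classes on a projective
variety of dimension $D$, then
\begin{equation}
\label{siu}
\vol(F-G)\geq F^D-D\,F^{D-1}G.
\end{equation}

Fix $1\leq k\leq n$.  For a $k$-tuple $j=(j_1,\dots,j_k)$ of
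nonnegative integers with sum $|j|\leq n$, and for $0\leq m\leq n$,
put
\[
\gamma(j)=c_{j_1}(\NN)\cdots c_{j_k}(\NN)\,H^{n-|j|},
\qquad
\Gamma_m=\max_{|j|\leq m}\gamma(j).
\]
The $\gamma(j)$ are nonnegative because $\NN$ is globally generated,
and $\Gamma_m\geq\Gamma_0=d>0$.

\begin{proposition}
\label{condition}
There is a constant $B$ depending only on $N$ such that, if $\tau\geq
B$ and
\[
\Gamma_n\geq\tau\,\Gamma_{n-1},
\]
then $q_k-(\tau/B)H$ and $u_k-(\tau/B)H$ are big.
\end{proposition}

\begin{proof}
On each of $G_k$ and $X_k$ we will find a nef class $F$ and a
universal constant $B_1$ such that, with $D$ the dimension,
\begin{equation}
\label{two}
F^{D-1}H\leq B_1\Gamma_{n-1},
\qquad
\Gamma_n\leq B_1(F^D+\Gamma_{n-1}).
\end{equation}
For $\tau\geq2B_1$ these give $F^D\geq\Gamma_n/(2B_1)$ and
$F^{D-1}H\leq B_1\Gamma_n/\tau$.  So by \eqref{siu} the class $F-tH$
is big for $0\leq t<\tau/(2DB_1^2)$.  In each case there will be
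universal $a,a_0>0$ such that $aq_k+a_0H-F$, respectively
$au_k+a_0H-F$, is effective or zero.  The proposition follows from
this.

\emph{The Grassmann bundle.}  As $\Omega_X(2)$ is globally generated,
$F=q_k+2kH$ is nef.  By the Gysin formula for Grassmann bundles
(\cite{F} Chapter 14), the direct image on $X$ of $F^{k(n-k)+m}$ is
\[
\sum_\lambda f_\lambda\,h_\lambda(\Omega_X(2)).
\]
Here $\lambda$ runs over the partitions of $m$ with at most $k$ parts,
and $f_\lambda>0$ is the number of standard tableaux of shape
$(\lambda_1+n-k,\dots,\lambda_k+n-k)$.  Each $h_\lambda$ is a $k\times
k$ determinant of Segre classes.  So the case $m=n-1$ and
\eqref{segre} give the first inequality of \eqref{two}.

If $|j|=n$, then by \eqref{segre} the number $\gamma(j)$ differs from
$\prod_ih_{j_i}(\Omega_X(2))$ by at most a universal multiple of
$\Gamma_{n-1}$.  By Pieri's rule this product is a universal
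combination of the $h_\lambda(\Omega_X(2))$ with $|\lambda|=n$ and at
most $k$ parts.  These numbers are nonnegative (\cite{F} Example
12.1.7), so each is at most $F^D$.  This gives the second inequality.

\emph{The jet tower.}  We recall the construction (\cite{De}, \cite{B}
\S3).  One starts from $X_0=X$ and $\FF_0=\Omega_X$.  Then
$X_i=\PP(\FF_{i-1})$ and $u_i=c_1(\OO_{X_i}(1))$, and $\FF_i$ is a
bundle of rank $n$ which sits in an exact sequence
\[
0\to\OO_{X_i}(1)\to\FF_i\to\Omega_{X_i/X_{i-1}}\to0.
\]
For $i\geq2$ the class $u_i-u_{i-1}$ is effective or zero.  The
classes defined recursively by
\[
\ell_i=u_i+2(H+\ell_1+\dots+\ell_{i-1})
\]
are nef (\cite{D2}, \cite{B} \S3.3).  We take $F=\ell_1+\dots+\ell_k$.
This is a combination of $H,u_1,\dots,u_k$ with positive universal
coefficients, so $a$ and $a_0$ exist.

The exact sequence, the relative Euler sequence and \eqref{segre} show
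inductively that
\begin{equation}
\label{tower}
h_j(\FF_i)=c_j(\NN)+\sum_{j'<j}c_{j'}(\NN)\,P_{ijj'}(H,u_1,\dots,u_i)
\end{equation}
with universal polynomials $P_{ijj'}$.  The direct image of
$u_{i+1}^{n-1+j}$ on $X_i$ is $h_j(\FF_i)$.  So each step down the
tower introduces at most one Chern class of $\NN$ into each term.
Hence any monomial of degree $D$ in $H,u_1,\dots,u_k$ which is
divisible by $H$ is a universal combination of the $\gamma(j)$ with
$|j|\leq n-1$.  This gives the first inequality of \eqref{two}.

For the second, consider for $|j|\leq n$ the nonnegative numbers
\[
w(j)=\ell_1^{n-1+j_1}\cdots\ell_k^{n-1+j_k}H^{n-|j|}.
\]
Write $j'\prec j$ if $j'_i<j_i$ at the last index $i$ where the two
tuples differ.  Since $\ell_k-u_k$ comes from $X_{k-1}$, formula
\eqref{tower} shows that the direct image of $\ell_k^{n-1+j_k}$ on
$X_{k-1}$ is $c_{j_k}(\NN)$ plus terms
$c_{j'}(\NN)P(H,u_1,\dots,u_{k-1})$ with $j'<j_k$.  These extra terms
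contribute only numbers $\gamma(\cdot)$ whose last index is smaller
than $j_k$.  Continuing down the tower with the leading term, we find
\[
w(j)=\gamma(j)+\sum_{j'\prec j}(\text{universal constant})\,\gamma(j').
\]
This system is unitriangular.  So each $\gamma(j)$ is a universal
combination of the $w(j')$.  If $|j'|=n$, then $w(j')\leq F^D$ because
the $\ell_i$ are nef.  If $|j'|<n$, then $w(j')$ is at most a
universal multiple of $\Gamma_{n-1}$ by the preceding paragraph.  This
gives the second inequality.
\end{proof}

\section{The Inverse B\'ezout Theorem}

In this section we compare $\NN$ with the normal bundle of a complete
intersection.  The tool is a theorem of Walsh, which refines one of
Chardin and Philippon \cite{CP}.

\begin{theorem}[\cite{Wa} Theorem 1.3]
\label{walsh}
For every $N$ there is a constant $C$ such that each irreducible
variety $V\subset\CC^N$ of codimension $c$ is an irreducible component
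of the zero set of $c$ polynomials $f_1,\dots,f_c$ with $\prod\deg
f_i\leq C\deg V$.
\end{theorem}

We need the hypersurfaces to be transversal at the generic point of
the variety.  This costs only a larger constant.

\begin{proposition}
\label{equations}
For every $N$ there is a constant $A\geq1$ with the following
property.  If $X\subset\PN$ is smooth and irreducible of codimension
$c$ and degree $d$, then there are forms $g_1,\dots,g_c$ vanishing on
$X$, of degrees $e_1,\dots,e_c$, such that $e_1\cdots e_c\leq Ad$ and
\[
(dg_1,\dots,dg_c):\ \NN\longrightarrow\bigoplus_{i=1}^c\OO_X(e_i)
\]
is generically an isomorphism.
\end{proposition}

\begin{proof}
We work in an affine chart meeting $X$, and homogenize at the end.
Take $f_1,\dots,f_c$ as in Theorem \ref{walsh}, of degrees
$d_1\leq\dots\leq d_c$.  Let $\OO$ be the local ring of $\CC^N$ at the
generic point of $X$.  The length of $\OO/(f_1,\dots,f_c)$ is the
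intersection multiplicity along $X$.  By the refined B\'ezout theorem
(\cite{F} \S12.3) it is at most $d_1\cdots d_c/d\leq C$.

Suppose we have found polynomials $g_1,\dots,g_{i-1}$ which are part
of a regular system of parameters of $\OO$, with $\deg g_a\leq
C_{i-1}d_a$ for $a<i$.  Then $R=\OO/(g_1,\dots,g_{i-1})$ is a regular
local ring of dimension $c-i+1$.  Let $\mm$ be its maximal ideal.  The
ring $R'=R/(f_{i+1},\dots,f_c)$ has dimension at least $1$.  If
$f_1,\dots,f_i$ all lie in $\mm^\nu$, then $\OO/(f_1,\dots,f_c)$
surjects onto $R'/\mm^\nu R'$, whose length is at least $\nu$.  Hence
one of $f_1,\dots,f_i$, call it $f$, has $\mm$-adic order $\nu$ in $R$
with $1\leq\nu\leq C$.

Number the coordinates so that $\Delta=\det(\partial g_a/\partial
x_b)_{a,b<i}$ is a unit of $\OO$.  For $i\leq b\leq N$ define a
derivation of the polynomial ring by
\[
D_b(\phi)=\det\frac{\partial(g_1,\dots,g_{i-1},\phi)}
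{\partial(x_1,\dots,x_{i-1},x_b)}.
\]
The $D_b$ kill $g_1,\dots,g_{i-1}$, so they act on $R$.  For $b'\geq
i$ we have $D_b(x_{b'})=\Delta$ if $b=b'$ and $0$ otherwise.  So they
form a basis of the $\CC$-derivations of $R$.

Now $R$ has derivations dual to a regular system of parameters, and
these act on the associated graded ring as partial derivatives.  Since
the characteristic is $0$, any element of finite order $\nu\geq1$ has
a derivative of order exactly $\nu-1$.  One of the $D_b$ therefore
produces such a derivative.  Applying $\nu-1$ suitable $D_b$ to $f$,
we obtain a polynomial $g_i$ of order $1$ in $R$.  So $g_1,\dots,g_i$
are part of a regular system of parameters of $\OO$, and
\[
\deg g_i\leq d_i+C\sum_{a<i}\deg g_a\leq(1+NCC_{i-1})\,d_i.
\]
The proposition follows by induction, with $C_0=1$,
$C_i=1+NCC_{i-1}$ and $A=C_N^N$.
\end{proof}

\section{The Chern Numbers of the Normal Bundle}

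In this section we verify the hypothesis of Proposition
\ref{condition}.

\subsection{Incidence Varieties}

Let $\EE$ be a bundle of rank $c$ on $X$ which is a quotient of
$V\otimes\OO_X$, with $\dim V=c+a+1$ and $a\geq0$.  Let $P$ be the
projective space of lines in $V$, and let $\xi$ be its hyperplane
class.  The zero scheme $I\subset X\times P$ of the tautological
section of $\EE\boxtimes\OO(1)$ is a $\PP^a$-bundle $\pi:I\to X$.  Its
class in $X\times P$ is $\sum_jc_j(\EE)\xi^{c-j}$.  Therefore
\begin{equation}
\label{push}
\pi_*(\xi^{a+j})=c_j(\EE)\qquad\text{for all }j\geq-a.
\end{equation}

By a \emph{test class} on $X$ we mean a product of Chern classes of
globally generated bundles; the class $H$ is allowed as a factor.
Taking a fiber product of incidence varieties, we see that each test
class is the direct image of a product of nef divisor classes on an
irreducible projective variety $T$ which is smooth over $X$.  In
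particular, test classes of codimension $n$ have nonnegative degree.

Write $\sigma_j(e)$ for the $j$th elementary symmetric function of
$e_1,\dots,e_c$.

\begin{lemma}
\label{upper}
Let $\EE$ be globally generated of rank $c$.  Suppose there is a map
$\EE\to\bigoplus_{i=1}^c\OO_X(e_i)$, with all $e_i\geq0$, which is
generically an isomorphism.  Then for every test class $\beta$ of
codimension $n-j$,
\[
0\leq c_j(\EE)\,\beta\leq\sigma_j(e)\,H^j\beta.
\]
\end{lemma}

\begin{proof}
Represent $\beta$ by a product $\tilde\beta$ of nef classes on $T$ as
above.  The preimage $I_T\subset T\times P$ of $I$ is irreducible of
codimension $c$.  The tautological section maps to sections
$t_1,\dots,t_c$ of the nef line bundles with classes $e_iH+\xi$.  Over
a dense open subset of $X$ their common zero locus is $I_T$.  So $I_T$
is one of its irreducible components.

Put $Z_0=T\times P$, and let $Z_i$ be a component of
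$Z_{i-1}\cap\{t_i=0\}$ containing $I_T$.  Then $Z_c=I_T$, so the
dimension must drop at every step.  Hence each class
$(e_iH+\xi)[Z_{i-1}]-[Z_i]$ is effective or zero.  Intersecting with
nef classes, we get
\[
[I_T]\,\xi^{a+j}\tilde\beta\leq
\prod_{i=1}^c(e_iH+\xi)\;\xi^{a+j}\tilde\beta.
\]
The left side is $c_j(\EE)\beta$, and the right side is
$\sigma_j(e)H^j\beta$.
\end{proof}

\subsection{The Weighting Argument}

We state the next result with a parameter $r$ so that it can be used
again in the last section.  For Theorem \ref{main} one takes $r=c$.

\begin{proposition}
\label{growth}
Let $\NN\to\bigoplus_{i=1}^c\OO_X(e_i)$ be generically an isomorphism,
with $e_1\geq\dots\geq e_c\geq1$.  Let $1\leq r\leq\min(c,n)$ and
$A\geq1$.  Suppose that
\begin{equation}
\label{lower}
c_r(\NN)\,\beta\geq A^{-1}e_1\cdots e_r\,H^r\beta
\end{equation}
for every test class $\beta$ of codimension $n-r$.  Then for $n/r\leq
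k\leq n$ we have
\[
\Gamma_n\geq\varepsilon\,e_r\,\Gamma_{n-1},
\]
where $\varepsilon>0$ depends only on $N$ and $A$.
\end{proposition}

\begin{proof}
Let $I$ be the incidence variety of $\NN$ formed with
$V=H^0(\PN,T_{\PN})$, so that $a$ is universal.  Let $I^k$ be its
$k$-fold fiber power over $X$, with nef classes $\xi_1,\dots,\xi_k$.
By \eqref{push},
\begin{equation}
\label{monomial}
\xi_1^{a+j_1}\cdots\xi_k^{a+j_k}H^{n-|j|}=\gamma(j),
\end{equation}
and a monomial of top degree vanishes if some $\xi_i$ has exponent
less than $a$.  Put $\kappa=\lceil n/r\rceil$, and write
$n=(\kappa-1)r+b$ with $1\leq b\leq r$.  We first work on $I^\kappa$,
so the tuples $j$ have length $\kappa$.

\emph{Choice of the weights.}  The first $\kappa-1$ factors receive
the weight $\eta=1/e_r$.  Put $M=\eta^re_1\cdots e_r$.  Since $\eta
e_i\geq1$ for $i\leq r$ and $\eta e_i\leq1$ for $i\geq r$, we have
\begin{equation}
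\label{eta}
\eta^i\sigma_i(e)\leq2^cM\qquad\text{for all }i.
\end{equation}

For the last factor consider the numbers $v_i=c_i(\NN)H^{n-i}$ for
$0\leq i\leq n$.  They are the intersection numbers $\xi^{a+i}H^{n-i}$
of two nef classes on the irreducible variety $I$.  By the
Khovanskii--Teissier inequalities (\cite{L} \S1.6) they form a
log-concave sequence without internal zeros.  We have $v_0=d>0$, and
$v_r>0$ by \eqref{lower}.  So we may put $\theta=v_{b-1}/v_b$.
Log-concavity, Lemma \ref{upper} and \eqref{lower} then give
\begin{equation}
\label{theta}
\theta^iv_i\leq\theta^bv_b\quad\text{for all }i,
\qquad
\theta\leq\frac{v_{r-1}}{v_r}
\leq\frac{A\,\sigma_{r-1}(e)}{e_1\cdots e_r}\leq\frac{2^cA}{e_r}.
\end{equation}

\emph{One weighted Chern number dominates.}  For $|j|\leq n$ put
\[
\tilde\gamma(j)=\eta^{j_1+\dots+j_{\kappa-1}}\,\theta^{j_\kappa}\,\gamma(j).
\]
Apply Lemma \ref{upper} in turn to each of the first $\kappa-1$ Chern
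classes in $\gamma(j)$.  With \eqref{eta} and \eqref{theta} this gives
\[
\tilde\gamma(j)\leq(2^cM)^{\kappa-1}\theta^{j_\kappa}v_{j_\kappa}
\leq(2^cM)^{\kappa-1}\theta^bv_b.
\]
On the other hand, the tuple $j^0=(r,\dots,r,b)$ has $|j^0|=n$.
Applying \eqref{lower} to its first $\kappa-1$ Chern classes gives
\[
\tilde\gamma(j^0)\geq(M/A)^{\kappa-1}\theta^bv_b>0.
\]
Therefore
\begin{equation}
\label{dominant}
\tilde\gamma(j)\leq(2^cA)^{\kappa-1}\,\tilde\gamma(j^0)
\qquad\text{whenever }|j|\leq n.
\end{equation}

\emph{A big divisor.}  Let $D=n+\kappa a$ be the dimension of
$I^\kappa$, and consider the nef class
\[
L=\eta(\xi_1+\dots+\xi_{\kappa-1})+\theta\,\xi_\kappa.
\]
By \eqref{monomial},
\[
L^{D-i}H^i=(\eta^{\kappa-1}\theta)^a\sum_{|j|=n-i}
\binom{D-i}{a+j_1,\dots,a+j_\kappa}\tilde\gamma(j).
\]
For $i=0$ the sum is at least $\tilde\gamma(j^0)$.  For $i=1$ it is at
most $\kappa^D(2^cA)^{\kappa-1}\tilde\gamma(j^0)$ by \eqref{dominant}.
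So Siu's inequality \eqref{siu} shows that $L-\varepsilon_1H$ is big
for some $\varepsilon_1>0$ depending only on $N$ and $A$.

\emph{Removal of the weights.}  Both $\eta$ and $\theta$ are at most
$2^cA/e_r$, and the $\xi_i$ are nef.  Hence
$\xi_1+\dots+\xi_\kappa-\varepsilon_2e_rH$ is big, where
$\varepsilon_2=\varepsilon_1/(2^cA)$.  Now let $\kappa\leq k\leq n$,
and put $\Xi=\xi_1+\dots+\xi_k$ and $D'=\dim I^k$.  Pulling back to
$I^k$, we see that $\Xi-\varepsilon_2e_rH$ is pseudoeffective.
Intersecting it with products of the nef classes $\Xi$ and $H$ gives
\[
\Xi^{D'-i}H^i\geq\varepsilon_2e_r\;\Xi^{D'-i-1}H^{i+1}
\qquad(0\leq i<n).
\]
We may assume $\varepsilon_2e_r\geq1$, since $\Gamma_n\geq\Gamma_{n-1}$
in any case.  Then $\Xi^{D'}\geq\varepsilon_2e_r\,\Xi^{D'-i}H^i$ for
$1\leq i\leq n$.  By \eqref{monomial} we have $\Xi^{D'}\leq
k^{D'}\Gamma_n$, and $\Xi^{D'-i}H^i\geq\gamma(j)$ for each $k$-tuple
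with $|j|=n-i$.  So $k^{D'}\Gamma_n\geq\varepsilon_2e_r\Gamma_{n-1}$,
as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\textup{(a)}]
Take the forms of Proposition \ref{equations}, ordered by decreasing
degree.  They are nonzero and vanish on $X$, so $e_c\geq s$.  The
self-intersection formula gives $c_c(\NN)=dH^c$, and $d\geq
A^{-1}e_1\cdots e_c$.  Since $c\leq n$, Proposition \ref{growth}
applies with $r=c$.  It gives
\begin{equation}
\label{result}
\Gamma_n\geq\varepsilon_0\,s\,\Gamma_{n-1}
\qquad\text{for }n/c\leq k\leq n,
\end{equation}
with $\varepsilon_0>0$ depending only on $N$.  Proposition
\ref{condition} now proves the assertion, with $s_0=B/\varepsilon_0$
and $\varepsilon=\varepsilon_0/B$.
\end{proof}

\section{Vanishing and Volume Computations}

We begin with the vanishing statement.  The use of the tangent map
follows Bogomolov and de Oliveira \cite{BO}.

\begin{lemma}
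\label{vanishing}
If $kc<n$ and $m=m_1+\dots+m_k>0$, then
\[
H^0(X,S^{m_1}\Omega_X\otimes\dots\otimes S^{m_k}\Omega_X)=0.
\]
\end{lemma}

\begin{proof}
Let $\widehat T\subset\OO_X^{N+1}$ be the bundle of affine cones over
the embedded tangent spaces.  It has rank $n+1$, and $\Omega_X(1)$ is
a subbundle of $\widehat T^\vee$.  So a section of our bundle may be
viewed as a section of the pullback of $\OO_X(-m)$ to the total space
$\mathcal T$ of $\widehat T^{\oplus k}$.  The fibers of the projection
$\mathcal T\to(\CC^{N+1})^k$ are closed subsets of $X$.  All their
components have dimension at least
\[
n+k(n+1)-k(N+1)=n-kc>0.
\]
A section of $\OO(-m)$ vanishes on every such component, and hence on
$\mathcal T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\textup{(b)}]
The direct image on $X$ of $\OO(mq_k)$ is the Schur power of
$\Omega_X$ for the partition $(m,\dots,m)$ with $k$ parts.  This is a
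direct summand of $(S^m\Omega_X)^{\otimes k}$.  The direct image of
$\OO(mu_k)$ is a subbundle of the Green--Griffiths jet bundle.  The
latter is filtered with quotients $S^{m_1}\Omega_X\otimes\dots\otimes
S^{m_k}\Omega_X$, where $\sum im_i=m$ \cite{De}.  So Lemma
\ref{vanishing} applies in both cases.
\end{proof}

\begin{proof}[Proof of Theorem \ref{volume}]
Take $k=1$ and $c=n$.  All implied constants below depend only on $n$.
If $\varepsilon_0s>1$, then \eqref{result} shows that
$\Gamma_n=c_n(\NN)=d^2$ and that $\Gamma_{n-1}\leq
d^2/(\varepsilon_0s)$.  By \eqref{segre}, the nef class $F=u_1+2H$ on
$\PP(\Omega_X)$ therefore satisfies
\[
F^{2n-1}=h_n(\Omega_X(2))=d^2+O(d^2/s),
\qquad
F^{2n-2}H=O(d^2/s).
\]
Now $\vol(\Omega_X)=\vol(F-2H)$.  This is at most $F^{2n-1}$, and by
\eqref{siu} it is at least $F^{2n-1}-2(2n-1)F^{2n-2}H$.  The first
assertion follows.

Resolve a dominant rational map to a morphism $f:\widetilde X\to X'$
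with $\widetilde X$ smooth.  Symmetric differentials are birational
invariants of smooth projective varieties, and $f^*\Omega_{X'}$ is a
subsheaf of $\Omega_{\widetilde X}$.  Volume is multiplied by the
degree under a generically finite pullback.  Hence
\[
\vol(\Omega_X)\geq\vol(f^*\Omega_{X'})=\deg(f)\,\vol(\Omega_{X'}).
\]
The second assertion now follows from the first, after enlarging $s_0$
and $B$.
\end{proof}

\section{The Relative Version of the Main Theorem}

Let $X\subset Y_{\reg}$ be as in Theorem \ref{relative}, and let
$c=N-n$, so that $r\leq c\leq n$.  There is an exact sequence
\[
0\to\NN'\to\NN\to\NN''\to0.
\]
Here $\NN'$ is the normal bundle of $X$ in $Y$, of rank $r$, and
$\NN''$ is the restriction to $X$ of the normal bundle of $Y_{\reg}$,
of rank $c-r$.  We first need a substitute for the formula
$c_c(\NN)=dH^c$.  The argument is Hartshorne's proof of Barth's
theorem \cite{Ha}, carried out in intersection cohomology.

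\begin{lemma}
\label{barth}
We have $c_r(\NN')=(d/\delta)H^r$ in $H^{2r}(X,\mathbb Q)$.
\end{lemma}

\begin{proof}
The self-intersection formula for $Y_{\reg}$ in the complement of the
singular locus of $Y$ gives $c_{c-r}(\NN'')=\delta H^{c-r}$.  Let
$\widetilde Y\to Y$ be a resolution which is an isomorphism over
$Y_{\reg}$.  We pull back the class $dH^c$ of $X$ from $\PN$ to
$\widetilde Y$.  The excess bundle is $\NN''$, so the excess
intersection formula gives $dH^c=\delta H^{c-r}[X]$ on $\widetilde Y$.
Thus the class
\[
p=[X]-(d/\delta)H^r\in H^{2r}(\widetilde Y,\mathbb Q)
\]
is killed by $H^{c-r}$.

The decomposition theorem \cite{BBD} provides a projection
$H^*(\widetilde Y,\mathbb Q)\to IH^*(Y,\mathbb Q)$ which commutes with
multiplication by $H$ and with restriction to $Y_{\reg}$.  Since $\dim
Y=n+r$, the hard Lefschetz theorem for intersection cohomology
\cite{BBD} says that $H^{n-r}$ is injective on $IH^{2r}(Y,\mathbb Q)$.
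As $c-r\leq n-r$, the image of $p$ is zero.  So $p$ vanishes on
$Y_{\reg}$.  Its restriction to $X$ is $c_r(\NN')-(d/\delta)H^r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{relative}]
We may assume $s\geq\delta$.  Among the forms of Proposition
\ref{equations} choose $r$ whose differentials generically span the
dual of $\NN'$.  None of them vanishes on $Y$.  So their degrees
satisfy
\[
e_1\geq\dots\geq e_r\geq s,\qquad e_1\cdots e_r\leq Ad.
\]
The hypersurfaces of degree $\delta$ which are cones over $Y$ cut it
out scheme-theoretically at its smooth points (see \cite{M}).  So
$c-r$ of them give a map $\NN''\to\OO_X(\delta)^{c-r}$ which is
generically an isomorphism.  Together these $c$ forms give a generic
isomorphism $\NN\to\bigoplus\OO_X(e_i)$, with
$e_{r+1}=\dots=e_c=\delta$.

We have $c(\NN')=c(\NN)/c(\NN'')$.  So $c_r(\NN)-c_r(\NN')$ is a
universal combination of terms $c_j(\NN)\mu$, where $j<r$ and $\mu$ is
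a product of Chern classes of $\NN''$.  Both $\NN$ and $\NN''$ are
globally generated, so Lemma \ref{upper} applies to each factor.  For
a test class $\beta$ of codimension $n-r$ it gives
\[
|c_r(\NN)\beta-c_r(\NN')\beta|
\leq B_2\,e_1\cdots e_{r-1}\,H^r\beta
\leq\frac{B_2Ad}{s}\,H^r\beta,
\]
where $B_2$ depends only on $N$ and $\delta$.  If $s\geq2B_2A\delta$,
then Lemma \ref{barth} yields
\[
c_r(\NN)\beta\geq\frac{d}{2\delta}\,H^r\beta
\geq\frac{e_1\cdots e_r}{2A\delta}\,H^r\beta.
\]
This is \eqref{lower} with $2A\delta$ in place of $A$.  Since $e_r\geq
s$, Propositions \ref{growth} and \ref{condition} complete the proof.
\end{proof}

\end{document}
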